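\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CA}{\mathcal{A}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\CL}{\mathcal{L}}\newcommand{\CH}{\mathcal{H}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\gp}{\mathfrak{p}}\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gm}{\mathfrak{m}}\newcommand{\gn}{\mathfrak{n}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\mult}{\operatorname{mult}}\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ha}{\mathrm{Ha}}\newcommand{\tor}{\mathrm{tor}}
\newcommand{\N}{\mathsf{N}}\newcommand{\G}{\mathsf{G}}\newcommand{\q}{\mathsf{q}}

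\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Wach lattices and the weights of mod $p$ Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ge5$ be unramified in a totally real field. We characterize the weights of the mod $p$ Hilbert modular eigenforms giving rise to a Galois representation, in terms of lattices in its $(\varphi,\Gamma)$-modules at primes over $p$. The existence half assumes a Taylor--Wiles hypothesis, and omits weights which are identically one at some prime. We deduce the geometric Serre weight conjecture of Diamond and Sasaki in all regular weights and in $p$-bounded partial weight one, as well as the equivalence of geometric and algebraic modularity. We also show that the conjecture fails in some larger irregular weights.
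\end{abstract}
\maketitle

\section{Introduction}

This paper determines the weights in which a mod $p$ Galois representation arises from a Hilbert modular form, forms being sections of line bundles in characteristic $p$. Over $\Q$ the answer is Edixhoven's refinement \cite{Ed} of the weight part of Serre's Conjecture. Over totally real fields it is the subject of conjectures of Diamond and Sasaki \cite{DS1,DS2}, whose study is one of the purposes of the theory developed in \cite{Di}.

Let $F\ne\Q$ be totally real, let $p\ge5$ be unramified in $F$, and let $\Sigma=\coprod_{\gp|p}\Sigma_\gp$ be the set of embeddings of $F$. An irreducible $\rho:G_F\to\GL_2(\Fpbar)$ is \emph{geometrically modular of weight} $(k,l)\in\Z^\Sigma\times\Z^\Sigma$ if it arises from a mod $p$ eigenform of that weight and of level prime to $p$. It is \emph{modular} if this holds for some weight. For \emph{regular} $k$ (all $k_j\ge2$) there is also the notion of \emph{algebraic} modularity of \cite{BDJ}, defined using quaternion algebras. Suppose that $\rho$ is modular and that $k\ge1$ lies in the \emph{minimal cone}, i.e., $pk_j\ge k_{j+1}$ for all $j$. Conjecture~7.3.2 of \cite{DS1} predicts that $\rho$ is geometrically modular of weight $(k,l)$ exactly when every $\rho_\gp=\rho|_{G_{F_\gp}}$ has a crystalline lift of weight $(k,l)$, i.e., with labelled Hodge--Tate weights $\{l_j,k_j+l_j-1\}$. Conjecture~7.5.2 predicts that geometric and algebraic modularity agree if $k$ is also regular.

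Our answer uses the notion of a \emph{Wach lattice of weight $(k,l)$} (Definition~\ref{def:wach}). This is a lattice in the $(\varphi,\Gamma)$-module of $\rho_\gp$ which looks like the reduction of the Wach module of a crystalline lift, but which is not required to lift. We write (TW) for the hypothesis that $\rho$ is modular, that $\rho|_{G_{F(\zeta_p)}}$ is irreducible, and that if $p=5$ the projective image of this restriction is not $A_5$.

\begin{ithm}\label{A}
Let $\rho$ be irreducible, and let $(k,l)$ be any weight with $k\ge1$.
\begin{enumerate}
\item If $\rho$ is geometrically modular of weight $(k,l)$, then every $\rho_\gp$ has a Wach lattice of weight $(k,l)$.
\item The converse holds if $\rho$ satisfies {\rm(TW)} and $k$ is not identically $1$ on any $\Sigma_\gp$.
\end{enumerate}
\end{ithm}

\begin{ithm}\label{B}
Let $\rho$ be irreducible and $k\ge1$. In {\rm(2)--(4)} assume {\rm(TW)}.
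\begin{enumerate}
\item If $\rho$ is geometrically modular of weight $(k,l)$ and $k\le p+1$ on $\Sigma_\gp$, then $\rho_\gp$ has a crystalline lift of weight $(k,l)$.
\item Suppose $k$ is not identically $1$ on any $\Sigma_\gp$. If every $\rho_\gp$ has a crystalline lift of weight $(k,l)$, then $\rho$ is geometrically modular of weight $(k,l)$. The converse holds if on each $\Sigma_\gp$ either $k\le p+1$, or $k$ is regular and in the minimal cone.
\item If $k$ is regular and in the minimal cone, then $\rho$ is geometrically modular of weight $(k,l)$ if and only if it is algebraically modular of that weight.
\item If no $\rho_\gp$ is scalar on inertia, then for each $l$ there is a weight $k_{\min}$ such that $\rho$ is geometrically modular of weight $(k,l)$ exactly when $k\ge_\Ha k_{\min}$.
\end{enumerate}
\end{ithm}

Some restriction on irregular weights is needed in (2), so that Theorem~\ref{A} is a corrected form of the conjecture.

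\begin{ithm}\label{C}
For every $p\ge5$ there are a field $F$ and a representation $\rho$ satisfying {\rm(TW)} for which {\rm\cite[Conj.~7.3.2]{DS1}} is false. One can take all $F_\gp$ of degree $3$, and $k=(1,p,2p+2)$ on each $\Sigma_\gp$.
\end{ithm}

The algebraic weights of $\rho$ are known under (TW) by \cite{GK,GLS1,GLS2}, and algebraic modularity implies geometric modularity by \cite{DS2}. S.~Yang \cite{SY} proved the converse for inert real quadratic fields, and for totally split $p\ge[F:\Q]$. Cases of partial weight one were treated in \cite{DS1} and by Wiersema \cite{W1,W2}. The closest work is that of Kansal, Levin and Savitt \cite{KLS}. For $p\ge7$ they reduce Theorem~\ref{B}(1) to its regular case for Hilbert and certain quaternionic forms. They report that D.~Yang and S.~Yang have announced a proof of that case for inert $p$. They also prove Theorem~\ref{B}(1) when $k=1$ on $\Sigma_\gp$, and we use this when $F_\gp=\Q_p$. We do not address their Hecke-algebra-valued statements. Nor do we construct forms whose weight is identically $1$ on some $\Sigma_\gp$, which is the companion form problem studied in \cite{GKa}.

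The local theory is in \S\ref{sec:local}. Wach lattices are the vertices of subtrees of Bruhat--Tits trees, and the weight-shifting operators become elementary moves in these trees. The congruence in Definition~\ref{def:wach} is a cyclotomic analogue of the constraints studied in \cite{BGK}, and Proposition~\ref{prop:rigid} is related to the intersection theorems of \cite{W2,KLS}. In \S\ref{sec:sym} we compare Wach lattices with Jordan--H\"older factors of symmetric powers.

We prove Theorem~\ref{A}(1) in \S\ref{sec:strata}. Restriction to Goren--Oort divisors is used in \cite{SY,KLS}. Here we formulate a statement for every stratum and argue by induction on the dimension. The induction starts from curves and from a Kodaira vanishing theorem as in \cite{SY}. In \S\ref{sec:exist} we prove Theorem~\ref{A}(2), using the effect of $T_\gp$ on $q$-expansions from \cite{Di} and developing the $\Theta$-operator method of \cite{DS1,W1}. Theorems~\ref{B} and~\ref{C} are deduced in \S\ref{sec:conj}.

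\subsection*{Notation}
Our conventions for weights and Galois representations are those of \cite{DS1}, so the cyclotomic character has Hodge--Tate weight $-1$. We let $\CO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$.

We index $\Sigma_\gp=\{\tau_j\}$ by $\Z/f_\gp\Z$, so that $\tau_{j+1}^p=\tau_j$ on the residue field. Let $e_j$ be the standard basis of $\Z^\Sigma$, and put
$$h_j=pe_{j+1}-e_j,\qquad b_j=pe_{j+1}+e_j.$$
For $J\subset\Sigma$ we write $e_J,h_J,b_J$ for the sums over $J$. We write $k\ge_\Ha k'$ if $k-k'$ is a non-negative integral combination of the $h_j$.

Everything depends on $l$ only modulo the lattice $\mathsf H$ spanned by the $h_j$. We usually record $(k,l)$ by
$$r=k-1\qquad\text{and its \emph{centre}}\qquad c=2l+r\bmod2\mathsf H.$$
The partial Hasse invariant $H_j$ shifts $(k,l)$ by $(h_j,0)$, and the operator $\Theta_j$ shifts it by $(b_j,-e_j)$. Both add $h_j$ to $c$. We therefore omit $c$ from the notation, with the following convention: \emph{adding $\pm h_j$ or $\pm b_j$ to $r$ adds $h_j$ to the centre, while reflecting an entry of $r$ in a multiple of $p$ leaves the centre unchanged.} In particular $|r|=(|r_j|)_j$ has the same centre as $r$.

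\section{Wach lattices}\label{sec:local}

In this section and the next we fix $\gp$, put $f=f_\gp$, and consider only the components of weights in $\Sigma_\gp$.

\subsection{The $(\varphi,\Gamma)$-module}
We use the coordinate $X$ on $\widehat{\mathbb G}_m$ for which $\varphi(X)=pX+X^p$, so that $\F_p^\times\subset\Gamma=\Z_p^\times$ acts linearly. Put $\gamma=1+p\in\Gamma$, $t=X^{p-1}$ and $\q=p+t$. Then
$$\varphi(t)=t\q^{p-1},\qquad \gamma(t)\equiv t\bmod t\q,\qquad \gamma(\q)/\q\equiv1+p\bmod\q.$$
Let $u=t\bmod\varpi$, $\Lambda=\F[[u]]$ and $\nabla=(1-\gamma)/u$. The Lubin--Tate group law gives $\gamma(X)/X=1+u-u^2+O(u^3)$ modulo $p$. Hence
\begin{equation}\label{nabla}
\begin{gathered}
\nabla u^i=iu^i+O(u^{i+1}),\qquad \nabla u^p=O(u^{2p-1}),\\
\nabla u^{p-1}=-u^{p-1}+u^p+O(u^{p+1}).
\end{gathered}
\end{equation}

The $\F_p^\times$-invariants of the \'etale $(\varphi,\Gamma)$-module of $\rho_\gp$ form a sum $\bigoplus_jM_j$ of two-dimensional $\F((u))$-spaces. We number them so that the residue field of $F_\gp$ acts on $M_{j-1}$ via $\tau_j$. Thus $\varphi$ maps $M_{j-1}$ to $M_j$. For a lattice $x\subset M_{j-1}$, let $\varphi x\subset M_j$ be the $\Lambda$-span of its image.

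\begin{definition}\label{def:wach}
Let $r=k-1\ge0$. A \emph{Wach lattice of weight} $(k,l)$ is a family of $\nabla$-stable $\Lambda$-lattices $x_j\subset M_j$ such that, for each $j$, the elementary divisors $u^a,u^b$ of $\varphi x_{j-1}$ relative to $x_j$ satisfy
$$a+b=2l_j+r_j,\qquad a,b\ge l_j,\qquad \{a,b\}\equiv\{l_j,l_j+r_j\}\bmod p.$$
We write $\N(r)$ for the assertion that such a lattice exists.
\end{definition}

\subsection{Crystalline lifts}
We use Berger's equivalence between lattices in crystalline representations and Wach modules (\cite{Be}; see \cite{CD} for coefficients). After taking $\F_p^\times$-invariants, a Wach module is a family of free modules $\mathbf N_j$ over $S=\CO[[t]]$. It has an action of $\gamma$ which is trivial modulo $t$, and commuting isomorphisms $\varphi^*\mathbf N_{j-1}[1/\q]\cong\mathbf N_j[1/\q]$. The $\tau_j$-labelled weights are the exponents of the elementary divisors of this isomorphism at $(\q)$.

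\begin{proposition}\label{prop:lift}
If $\rho_\gp$ has a crystalline lift of weight $(k,l)$, then $\N(r)$ holds. The converse is true if $r\le p$.
\end{proposition}
\begin{proof}
Given a lift, take $x_j=\mathbf N_j/\varpi$. The first two conditions on $a,b$ are clear. Put $\mathbf N'=\varphi^*\mathbf N_{j-1}$. Then $\gamma$ acts on $\q^{-i}\mathbf N'/\q^{1-i}\mathbf N'$ by $(1+p)^{-i}$. Filtering by the $\q^{-i}\mathbf N'$, we see that the eigenvalues of $\gamma$ on $\mathbf N_j/\q$ are $(1+p)^{-i}$ for $i\in\{l_j,l_j+r_j\}$. Since $(1-\gamma)/t=(\gamma-1)/p$ there, the eigenvalues of $\nabla$ on $x_j/ux_j$ are $-l_j$ and $-l_j-r_j$. Filtering instead by the $u^{-i}\varphi x_{j-1}$ shows that they are $-a$ and $-b$.

For the converse, twist by a crystalline character so that $l=0$. As $r\le p$, we have $\{a,b\}=\{0,r_j\}$. Choose bases in which $\gamma$ has matrices $G_j\equiv1\bmod u$ and $\varphi$ has matrices $\Delta_jB_j$, where $\Delta_j=\operatorname{diag}(1,\q^{r_j})$ and $B_j$ is invertible. That $\varphi$ and $\gamma$ commute means that
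$$\varepsilon_j:=\Delta_jW_j\gamma(\Delta_j)^{-1}-G_j=0,\qquad\text{where }W_j=B_j\varphi(G_{j-1})\gamma(B_j)^{-1}.$$
We try to lift $(B_j,G_j)$ to a solution over $S$, one power of $\varpi$ at a time. For any lifts with $G_j\equiv1\bmod t$, we have $W_j\equiv1\bmod t\q$. Hence $\varepsilon_j\in t\CE_j$, where $\CE_j=M_2(S)+\q^{1-r_j}SE_{12}$. Suppose $\varepsilon_j\equiv0\bmod\varpi^n$. Replacing $B_j$ by $(1+\varpi^nC_j)B_j$ and $G_j$ by $G_j+\varpi^nQ_j$ changes $\varepsilon_j/\varpi^n\bmod\varpi$ by
\begin{equation}\label{lin}
\Delta_j\bigl(C_jW_j-W_j\gamma(C_j)+B_j\varphi(Q_{j-1})\gamma(B_j)^{-1}\bigr)\gamma(\Delta_j)^{-1}-Q_j.
\end{equation}
So it suffices that these expressions, for $Q_j\in uM_2(\Lambda)$, fill out $\bigoplus u\CE_j/\varpi$.

For $1\le i<r_j$, the contribution of $C_j=u^iE_{12}$ has $(1,2)$-entry $iu^{i+1-r_j}+\cdots$, and its other entries are divisible by $u^2$. These contributions form a basis of $u\CE_j/\varpi$ modulo $uM_2(\Lambda)$. Given $Q$, choose $C_j$ in the span of these $u^iE_{12}$ so that \eqref{lin} lies in $uM_2(\Lambda)$, and write the result as $(\Psi-1)Q$. We need $\Psi-1$ to be surjective.

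The operator $\Psi$ maps $u^iM_2(\Lambda)$ into $u^{i+1}M_2(\Lambda)$ for $i\ge2$. Modulo $u^2$ it takes values in the lines $\F uE_{12}$. Its $j$-th component kills $uE_{12}$ modulo $u^2$ if $r_j\le p-2$. It also does so if $u$ divides $B_{j,11}$, since the $(1,2)$-entry of $B_jE_{12}\gamma(B_j)^{-1}$ is a multiple of $B_{j,11}\gamma(B_{j,11})$. So $\Psi$ is topologically nilpotent, and we are done, unless $r_j\ge p-1$ and $B_{j,11}$ is a unit for all $j$.

In that case $\varphi$ is not nilpotent modulo $u$, so $x$ has a unit-root summand of rank one, which is $\gamma$-stable. Thus $\rho_\gp$ is an extension of $\chi_2$ by $\chi_1$, where $\chi_1$ and $\chi_2$ have crystalline lifts of weights $0$ and $r$. Every extension of these lifts is crystalline, because $r\ge2$. If $\chi_1/\chi_2$ is not cyclotomic, then $H^2(G_{F_\gp},\chi_1/\chi_2)=0$ and the extension class lifts. If it is cyclotomic, then $r=(p,\dots,p)$, and the class lifts after a suitable unramified twist of the lift of $\chi_1$; see the proof of \cite[Thm.~9.1]{GLS1}.
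\end{proof}

\subsection{The tree}
Suppose that $\nabla$-stable lattices exist. They are closed under sums, intersections and homotheties, so they define a subtree $\CT_j$ of the Bruhat--Tits tree of $M_j$. The map $\varphi:\CT_{j-1}\to\CT_j$ multiplies distances by $p$.

The neighbours of $x$ in $\CT_j$ correspond to the $\nabla$-stable lines in $x/ux$. If $\nabla$ acts by $\alpha$ on such a line and by $\beta$ on the quotient, its eigenvalues at the neighbour are $\alpha$ and $\beta+1$. At a vertex $\varphi x$ the operator $\nabla$ is zero modulo $u$. Hence all eigenvalues lie in $\F_p$, and every vertex has a neighbour. Call a vertex \emph{special} if its two eigenvalues are equal. Every other vertex has exactly two neighbours. It follows that $\CT_j$ is a union of paths of length $p$ which join special vertices and meet only at their ends. We call these paths \emph{alcoves}. The map $\varphi$ takes edges onto alcoves.

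A \emph{gallery} is a map $w:\Z\to\CT_j$ taking each interval $[pi,p(i+1)]$ isometrically onto an alcove. Let $z$ be special, and let $x$ be at distance $d$ from $z$. For $n\ge0$, there is a gallery with $w(0)=z$ and $w(n)=x$ if and only if $d\le n$ and $d\equiv\pm n\bmod2p$.

The \emph{centre} of a family of vertices $(x_j)$ is the vector of valuations of the determinants of the $\varphi x_{j-1}$ relative to the $x_j$. It is well defined modulo $2\mathsf H$, and moving $x_j$ to a neighbour adds $h_j$ to it. So two families have the same centre if and only if all the distances $d(x_j,x'_j)$ are even. In these terms, $\N(r)$ asserts the existence of a family of centre $c$ together with galleries of length $r_j$ from $\varphi x_{j-1}$ to $x_j$.

\begin{lemma}\label{lem:leaf}
Let $z$ be the other end of an alcove at $\varphi x$. Then either $z=\varphi x'$ for a neighbour $x'$ of $x$, or $z$ has only one neighbour. The first alternative holds if $\nabla$ is scalar on $x/ux$.
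\end{lemma}
\begin{proof}
Choose a basis $v_1,v_2$ of $x$ such that the alcove starts in the direction of $\varphi v_1$. Let $\alpha$ be the coefficient of $v_2$ in $\nabla v_1\bmod u$. A lattice at distance $d\le p+1$ in this direction is spanned by $\varphi v_1+y\varphi v_2$ and $u^d\varphi v_2$, for some $y\in u\Lambda$. If it is $\nabla$-stable, then
$$\nabla y+\alpha u^{p-1}\equiv0\bmod(u^d,u^{p-1}y).$$
By \eqref{nabla}, this gives $y\equiv\alpha u^{p-1}\bmod u^p$ if $d\ge p$, and forces $\alpha=0$ if $d=p+1$. When $\alpha=0$ we can take $x'=\langle v_1,uv_2\rangle$.
\end{proof}

\begin{lemma}\label{lem:descent}
Suppose $\N(r)$ holds and $r_{j+1}>p$. Then $\N(r')$ holds for some non-zero $r'\ge0$ of one of the following forms: $r'=r-h_j$; $r'=r-b_j$; or $r_{j+1}<2p$ and $r'$ is obtained by replacing $r_{j+1}$ by $2p-r_{j+1}$.
\end{lemma}
\begin{proof}
Let $w$ be the gallery from $\varphi x_j$ to $x_{j+1}$. If $w(p)$ has only one neighbour, then $w$ turns back there. For $r_{j+1}<2p$ this gives the third form. For $r_{j+1}\ge2p$, we can replace the first two alcoves by a return trip along the image of an edge. So by Lemma~\ref{lem:leaf} we may assume $w(p)=\varphi x'_j$. Replace $x_j$ by $x'_j$. This removes the first alcove of $w$, and lengthens or shortens the gallery ending at $x_j$ by one step.

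The result is zero only if $f=1$, $r=p+1$ and $\varphi x'=x'$. In that case, the neighbour $x''$ of $x'$ given by an eigenline of $\varphi$ satisfies $d(\varphi x'',x'')=p-1$, which gives the third form.
\end{proof}

\subsection{Chains}\label{ss:chains}
We now define the conditions which will correspond to Goren--Oort strata. Let $T\subset\Sigma_\gp$ and $r\in\Z^f$. A \emph{$T$-chain of weight $r$} is a family of galleries $w_j$ in $\CT_j$ such that $(w_j(r_j))_j$ has centre $c$, and such that for each $j$ at least one of the following holds:
\begin{itemize}
\item[$(0_j)$] $w_{j+1}(0)=\varphi w_j(r_j)$;
\item[$(1_j)$] $j\in T$ and $w_{j+1}(p)=\varphi w_j(r_j+1)$.
\end{itemize}
Sorting the indices by these alternatives, we see that
\begin{equation}\label{chainN}
\text{a $T$-chain of weight $r$ exists}\iff\N(|r-h_J|)\text{ holds for some }J\subset T.
\end{equation}

Suppose $T\ne\Sigma_\gp$. Then $r$ is congruent, modulo the $b_j$ for $j\in T$, to a unique \emph{normalized} weight, meaning one with $0\le r_{j+1}\le p-1$ for all $j\in T$. We write $\N(T,r)$ if there is a $T$-chain of this normalized weight. For $r\ge0$, $\N(\emptyset,r)$ is just $\N(r)$.

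\begin{lemma}\label{lem:moves}
Let $r$ be normalized for $T$, and let $a\notin T$. Assume that $T=\emptyset$ or $T\cup\{a\}\ne\Sigma_\gp$.
\begin{enumerate}
\item If $r_{a+1}\ge0$, then $\N(T,r)$ implies $\N(T,r+b_a)$ and $\N(T,r+h_a)$. (For the latter, assume $r\ge1$ if $f=1$.)
\item If $r_{a+1}\ge p$ and $T\cup\{a\}\ne\Sigma_\gp$, then $\N(T\cup\{a\},r)$ implies $\N(T,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first deal with carrying. Suppose that $a-1\in T$, and that $\tilde r$ is normalized except that $\tilde r_a=p$. Its normalization is $\hat r=\tilde r-b_{a-1}+b_{a-2}-\cdots\pm b_i$ for some $i$. We claim that $T$-chains of weights $\tilde r$ and $\hat r$ exist simultaneously.

On the interval $(i,a]$ the two weights read $(\dots,p-1,0,p)$ and $(\dots,0,p-1,0)$. Given a chain of either weight, and $j\in(i,a]$, put $z_j=w_j(0)$ if the $j$-th entry is zero, and $z_j=w_j(p)$ otherwise. Put $z_i=w_i(\max(\tilde r_i,\hat r_i))$. For $i\le j<a$, either of $(0_j)$ and $(1_j)$ implies that $\varphi z_j$ and $z_{j+1}$ are the ends of an alcove. Take that alcove, suitably oriented, as $w_{j+1}[0,p]$, and keep the other galleries. This gives a chain of the other weight with the same $z_j$. Its centre has changed by $\sum_{i\le j<a}h_j$, as required.

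For (1), we may therefore assume that both $r_a$ and $r_a\pm1$ lie in $[0,p]$ if $a-1\in T$. Insert the alcove from $\varphi w_a(r_a\pm1)$ to $\varphi w_a(r_a)$ at the start of $w_{a+1}|_{[0,\infty)}$. This gives a $T$-chain of weight $r+b_a$ or $r+h_a$.

For (2), let $s=\lfloor r_{a+1}/p\rfloor\ge1$. The normalization $r'$ of $r-sb_a$ for $T$ is also the normalization of $r$ for $T\cup\{a\}$. Take a $(T\cup\{a\})$-chain of weight $r'$. If it satisfies $(0_a)$, apply (1) $s$ times. If it satisfies $(1_a)$, insert the alcove from $w_{a+1}(p)$ to $w_{a+1}(0)$ at the start of $w_{a+1}|_{[0,\infty)}$. This gives a $T$-chain of weight $r'+b_a$, and we apply (1) $s-1$ times.
\end{proof}

\subsection{Rigidity}
For small weights, two chains cannot be far apart.

\begin{proposition}\label{prop:rigid}
Let $0\le r\le p-1$, and let $a,b\notin T$ be distinct. Suppose that $r_{a+1}\le p-3$ and that there is a $(T\cup\{a\})$-chain $w$ of weight $r$. Then there is a $T$-chain of weight $r$ in each of the following cases:
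\begin{enumerate}
\item there is a $(T\cup\{b\})$-chain $w'$ of weight $r$, and $r_{b+1}\le p-3$;
\item there is a $(T\cup\{b\})$-chain $w'$ of weight $r$, and $r_a\ne p-1$;
\item there is a $T$-chain $w'$ of weight $r+h_a$, and $r_a=p-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
In case (3), shift the parameter of $w'_{a+1}$ by $p$. Then $w'$ satisfies the conditions for weight $r$, except that $(0_a)$ is replaced by the condition that $w'_{a+1}(0)$ and $\varphi w'_a(p-2)$ are the ends of an alcove.

Let $pD_j$ be the distance between the midpoints of the alcoves $w_j[0,p]$ and $w'_j[0,p]$. Let $\delta_j$ be the distance between the midpoints of the edges $w_j[r_j,r_j+1]$ and $w'_j[r_j,r_j+1]$. The triangle inequality gives $\delta_j\le D_{j+1}+2$, except that $\delta_a\le D_{a+1}+4$ in case (3).

As the centres agree, $d(w_j(0),w'_j(0))$ is even. Hence:
\begin{itemize}
\item if $D_j=0$, the two galleries agree on $[0,p]$;
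\item if $D_j=1$, then either $w_j(0)=w'_j(0)$ and $\delta_j=2r_j+1$, or $w_j(p)=w'_j(p)$ and $\delta_j=2(p-r_j)-1$;
\item if $D_j=2$ then $\delta_j=2p$, and if $D_j\ge3$ then $\delta_j>p(D_j-1)$.
\end{itemize}
Taking $D_j$ maximal and using $p\ge5$, we find that all $D_j\le1$. Then $\delta_{a+1}\le3$, and as $r_{a+1}\le p-3$ it follows that
$$w_{a+1}(0)=w'_{a+1}(0).$$

In case (1) we also have $w_{b+1}(0)=w'_{b+1}(0)$. Using $w$ on the cyclic interval $(a,b]$ and $w'$ on $(b,a]$ gives a $T$-chain.

In the other cases we may assume that $w$ satisfies $(1_a)$. In case (2), $w_a(r_a+1)$ is then adjacent to $w'_a(r_a)$. If $D_a=1$, their distance is $2r_a+1$ or $2(p-r_a)-1$, so we must be in the first situation with $r_a=0$. Whether $D_a$ is $0$ or $1$, we get $w_a(r_a)=w'_a(r_a)$. So $w$ satisfies $(0_a)$.

In case (3), the special vertex $w_a(p)$ is within distance $2$ of $w'_a(p-2)$, so it equals $w'_a(p)$. The vertex $w'_{a+1}(0)$ is at distance $p$ from the images of both, so it is $\varphi w'_a(p-1)$. So $w'$ satisfies $(0_a)$.
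\end{proof}

\section{Symmetric powers}\label{sec:sym}

\subsection{Characters}
Let $\xi_j,\eta_j$ be the eigenvalues on the standard representation of $\GL_2(\CO_F/\gp)$ via $\tau_j$, so that $\xi_j=\xi_{j+1}^p$ and $\eta_j=\eta_{j+1}^p$. Put $\det_j=\xi_j\eta_j$ and $[n]_j=(\xi_j^n-\eta_j^n)/(\xi_j-\eta_j)$. We let $V(r)$ be the virtual representation with Brauer character $\prod_j\det_j^{l_j}[r_j]_j$. For $r\ge1$ it is the class of $\bigotimes_j\det_j^{l_j}\otimes\Sym_j^{k_j-2}$, and in general $V(r)=\pm V(|r|)$.

The irreducible representations, or \emph{Serre weights}, are the $V(d)$ with $1\le d\le p$. We call $V(d)$ a Serre weight \emph{of $\rho_\gp$} if $\N(d)$ holds. By Proposition~\ref{prop:lift} this agrees with the usual definition by crystalline lifts.

Computing the product of a character with $\xi_j+\eta_j=\xi_{j+1}^p+\eta_{j+1}^p$ in two ways gives
\begin{equation}\label{three}
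V(r)-V(r-h_j)=V(r-b_j)-V(r-b_j-h_j).
\end{equation}
Therefore $V(T,r)=\sum_{J\subset T}(-1)^{|J|}V(r-h_J)$ depends on $r$ only modulo the $b_j$ for $j\in T$.

\begin{lemma}\label{lem:JH}
Let $T\ne\Sigma_\gp$. If a Serre weight of $\rho_\gp$ has non-zero coefficient in $V(T,r)$, then $\N(T,r)$ holds.
\end{lemma}
\begin{proof}
By \eqref{chainN} we may assume $T=\emptyset$ and $r\ge1$. There is nothing to prove if $r\le p$. If $r_{j+1}>p$, the Serre weight occurs in one of the three other terms of \eqref{three}. Apply induction on $\sum r_j$, together with Lemma~\ref{lem:moves}(1) and the criterion for the existence of galleries.
\end{proof}

We will need one explicit value. If $f$ is odd, $T=\Sigma_\gp\smallsetminus\{a\}$ and $k=se_a$, then
\begin{equation}\label{curveV}
V(T,r)=[s-1]_a\cdot{\det}^{\,l-e_T}.
\end{equation}
To see this, use the identity
$$[m]_j[n]_{j+1}-[m+1]_j[n-p]_{j+1}={\det}_{j+1}^{\,n-p}\,[pm+p-n]_{j+1}$$
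for $j=a+1,a+3,\dots,a-2$. Its right side is $\det_j^{-1}\det_{j+1}^{-1}$ for $(m,n)=(-1,-1)$, and zero for $(m,n)=(-1,0)$. The latter kills, from left to right, all terms in which $J$ contains one of $a+2,a+4,\dots,a-1$.

\subsection{The minimal cone}
Inside the minimal cone, and slightly beyond it, Lemma~\ref{lem:JH} has a converse.

\begin{proposition}\label{prop:cone}
Suppose that $f\ge2$, that $r\ge1$, and that $r_{j+1}\le p(r_j+1)$ for all $j$. If $\N(r)$ holds, then $V(r)$ contains a Serre weight of $\rho_\gp$.
\end{proposition}
\begin{proof}
We consider data consisting of vertices $y_j$ and integers $m_j\ge1$ and $o_j\in[-p,p]$. Writing $d_j=p-|o_j|$ and $n_j=pm_{j-1}+o_j$, we require that
\begin{itemize}
\item $d(\varphi y_{j-1},y_j)=d_j$ for all $j$, and $d\ne0$;
\item the centre of $y$ is $c+\sum(m_j-1)h_j$;
\item $|n_j-r_j|<m_j$, and $n_j+r_j+m_j$ is odd, for all $j$.
\end{itemize}

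\emph{Step 1: such data exist for every non-zero $r\ge0$ satisfying $\N(r)$.} If $r\le p$, take $m=1$ and $o=r-p$. Otherwise take data for the weight $r'$ of Lemma~\ref{lem:descent}. For the first two forms of $r'$, increase $m_j$ by one. For the third, change the sign of $o_{j+1}$ if $m_j=1$. If $m_j\ge2$ no change is needed, since then $n_{j+1}\ge p$.

\emph{Step 2: we may assume $n\ge1$.} Suppose $n_j=0$. Then $y_j=\varphi y_{j-1}$ and $m_j>r_j$. By Lemma~\ref{lem:leaf} we can move $y_j$ to a neighbour so that $(d_j,d_{j+1})$ becomes $(1,p-d_{j+1})$.

If $o_{j+1}\ne0$, put $\epsilon=\sgn(o_{j+1})$, and replace $(o_j,m_j,o_{j+1})$ by $(1-p,\,m_j+\epsilon,\,o_{j+1}-p\epsilon)$. If $o_{j+1}=0$, move $y_j$ one step further, so that $(d_j,d_{j+1})=(2,p)$, and replace $o_j$ by $2-p$. In both cases the requirements are preserved, $n_j$ becomes positive, and the other $n_i$ are unchanged.

\emph{Step 3: we may assume $d\ge1$.} If not, there is a $j$ with $d_j\ne0$ and $d_{j+1}=0$. Replace $m_j$ by $n_{j+1}/p=m_j\pm1$ and $o_{j+1}$ by $0$. Change $o_j$ by $\pm1$ so that $n_j$ moves towards $r_j$, or upwards if $n_j=r_j$. Move $y_j$ to the neighbour with the resulting value of $d_j$; then $d_{j+1}$ becomes $p$. The requirements are preserved (if $n_j=r_j$, note that $m_j$ was odd), and $n$ remains positive.

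This may create a zero at $j$, so we repeat. Once the place $j+1$ has been repaired, it can become zero again only after the place $j+2$ has been repaired $p$ times. So no place is the first to be repaired twice, and the process stops.

\emph{Step 4: we may assume $m_j<n_j+r_j$ for all $j$.} If not, then $m_j\ge n_j+r_j+1\ge r_j+2$ for some $j$. Replace $m_j$ by $m_j-2$, which still exceeds $|n_j-r_j|$, and replace $o_{j+1}$ by $|o_{j+1}|$. In terms of the old values, the new $n_{j+1}$ is the reflection of $pm_j-|o_{j+1}|$ in $p(m_j-1)$, and
$$r_{j+1}\le p(r_j+1)\le p(m_j-1)\le pm_j-|o_{j+1}|\le n_{j+1}.$$
So $|n_{j+1}-r_{j+1}|$ does not increase. Repeat as necessary.

\emph{Step 5.} We conclude by a trace argument in the style of Chastkofsky and Jantzen \cite{Ja}. Let $R$ be the polynomial ring in the $\xi_j+\eta_j$ over the group ring of the determinant characters. Let $\Fr$ be its endomorphism $(\xi_j,\eta_j)\mapsto(\xi_{j+1}^p,\eta_{j+1}^p)$. The Grothendieck ring is the quotient of $R$ by the relations $\Fr P=P$. The elements $[m]=\prod[m_j]_j$ for $m\ge1$ form a basis of $R$, and those with $m\le p$ form a basis of $R$ over $\Fr R$. So for $V\in R$ we may define operators $A_d(V)$ on $R$ by
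$$VP=\sum_{1\le d\le p}[d]\cdot\Fr(A_d(V)P).$$
If $[m']$ occurs in $A_d(V)[m]$, then $d_j-1+p(m'_{j-1}-1)\le\deg_jV+m_j-1$ for all $j$. Hence $A_d(V)$ has a trace, and the operators $A_d(V\Fr P)=P\circ A_d(V)$ and $A_d(VP)=A_d(V)\circ P$ have the same trace. The trace thus depends only on the class of $V$ in the Grothendieck ring. If $V=[d']$ is irreducible, the same inequality shows that the only non-zero diagonal entries have either $m=1$ and $d'=d$, or $m=2$, $d=1$ and $d'=p$ in every component.

For $V=V(r)$ all entries of $A_d(V)$ are effective. This follows from the Clebsch--Gordan rule and the formula, valid up to determinants for $|o|<p$,
$$[pm+o]_j=[p-|o|]_j\,\Fr[m]_{j-1}+[\,|o|\,]_j\,\Fr[m+\sgn o]_{j-1}.$$
Our data satisfy the triangle inequalities, so $[n_j]_j$ occurs in $[r_j]_j[m_j]_j$. Hence the diagonal entry at $m$ is non-zero. Comparing degrees shows that the twist of $[d]$ which appears has the centre of $y$. So either $V(r)$ contains $V(d)$, or $d=(1,\dots,1)$ and $V(r)$ contains $V(d+h_{\Sigma_\gp})$. Both are Serre weights of $\rho_\gp$, the second by Lemma~\ref{lem:moves}(1).
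\end{proof}

\section{Goren--Oort strata}\label{sec:strata}

In this section we prove Theorem~\ref{A}(1). We assume only that $\rho$ is irreducible.

\subsection{Recollections}\label{ss:recall}
Let $Y$ be the Hilbert modular variety over $\Fpbar$ of sufficiently small level $U$ prime to $p$. Let $\CA_{k,l}=\bigotimes\omega_j^{k_j}\delta_j^{l_j}$ be the automorphic line bundle, and let $\gm$ be the maximal ideal attached to $\rho$ in the Hecke algebra away from $p$ and the level. For $T\subset\Sigma$, let $Z_T$ be the common zero locus of the $H_j$ for $j\in T$. We use the following facts.

\smallskip\noindent
(G1) \cite{GO} The scheme $Z_T$ is smooth of codimension $|T|$, and each of its components meets $Z_\Sigma$. If $T\ne\emptyset$, it is projective and $\bigotimes\omega_j$ is ample on it. Kodaira--Spencer identifies $\Omega^1_{Z_T}$ with $\bigoplus_{j\notin T}\omega_j^2\delta_j^{-1}$. There are Hecke-equivariant isomorphisms $\delta_j\cong\delta_{j+1}^p$ on $Y$, and $\omega_j\omega_{j+1}^p\cong\delta_j$ on $Z_j$. So the restriction of $\CA_{k,l}$ to $Z_T$ depends on $r$ only modulo the $b_j$ for $j\in T$.

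\smallskip\noindent
(G2) \cite[\S8]{DS1}, \cite[\S5]{theta} The Hecke-equivariant differential operator $\Theta_j$ commutes with multiplication by every $H_i$. Modulo $H_j$, it is multiplication by $k_j$ times a nowhere vanishing section. It multiplies the coefficient of $q^m$ by $\tau_j(m)$, so that $\Theta_j^p=H_j^pH_{j-1}\Theta_{j-1}$.

\smallskip\noindent
(G3) \cite[\S9.8]{DS1}, \cite[\S6]{theta} The partial Frobenius operator $V_\gp$ is pull-back along a finite surjective Hecke-equivariant endomorphism of $Y$. It sends $\omega_j$ and $H_j$ to $\omega_{j+1}^p$ and $H_{j+1}^p$ for $j\in\Sigma_\gp$, and fixes the others. On $q$-expansions it multiplies exponents by a uniformizer at $\gp$.

\smallskip\noindent
(G4) \cite[Thm.~5.2]{TX} Each $Z_T$ is, Hecke-equivariantly, an iterated $\PP^1$-bundle over the special fibre of a quaternionic Shimura variety. There is one $\PP^1$ for each maximal string of odd length in $T$, not counting the full sets $\Sigma_\gp$. If $J\cap(J+1)=\emptyset$, the fibres $(\PP^1)^J$ of $Z_J$ are obtained by varying only the components of the Dieudonn\'e module indexed by $J$. In particular $\omega_i$ is trivial on them for $i\notin J\cup(J+1)$.

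\smallskip
Spaces of forms are finite-dimensional by the Koecher Principle. Forms in the $\gm$-part are cuspidal, since the eigenvalues on constant terms are Eisenstein (see \cite[\S\S3.7, 6.3]{Di}).

\subsection{Algebraic modularity}\label{ss:alg}
We extend the notation $V(r)$ and $V(T,r)$ to $\GL_2(\CO_F/p)$ by taking tensor products. Let $B$ be the quaternion algebra split at all finite places and at most one infinite place. Localized at $\gm$, its forms of level $U$ depend exactly on the coefficient system; in the indefinite case we take $H^1$ of the Shimura curve. Their dimension, halved in the indefinite case, defines an additive function $\mult\ge0$ on representations of $\GL_2(\CO_F/p)$. We normalize it as in \cite[\S7.5]{DS1}, so that $\rho$ is algebraically modular of a regular weight $r$ if and only if $\mult V(r)>0$ for some $U$.

Say that a character of the finite ideles prime to $p$ has \emph{type} $n$ if it is $\alpha\mapsto\alpha^n$ on totally positive elements prime to $p$. Twisting by such a character shifts $l$ by $n$, and $n$ may be half-integral. By \cite[\S\S3--5]{DS2}, after twisting by a mod $p$ character $\chi$ of type $l+k/2$, both $\CA_{k,l}$ and the quaternionic coefficients lift to characteristic zero in weight $(k,-k/2)$. By the Jacquet--Langlands correspondence, for regular $k$ the corresponding $\gm$-part of the space of characteristic zero cusp forms has dimension $\mult V(r)$.

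\begin{lemma}\label{lem:algcris}
If $\rho$ is algebraically modular of weight $(k,l)$, then every $\rho_\gp$ has a crystalline lift of weight $(k,l)$.
\end{lemma}
\begin{proof}
We use the twisting device of Blasius and Rogawski \cite{BR}. There is a cuspidal $\pi$ of weight $(k,-k/2)$, unramified at $p$, whose reduction twisted by $\chi$ gives $\rho$. Choose a CM quadratic extension $E/F$ in which every $\gp$ splits, such that $\pi_E$ is cuspidal and $\rho|_{G_E}$ is irreducible. Choose a Hecke character $\psi$ of $E$, unramified at $p$, which restricts on $\A_F^\times$ to the inverse of the unitary part of the central character of $\pi$. We take it to be of type $n$, where $n=\pm k_j/2$ at the two embeddings over $\tau_j$.

Then $\pi_E\otimes\psi$ is regular algebraic and polarizable, of weight $(k,n-k/2)$. Its Galois representation is crystalline of that weight at the places over $p$ \cite[Thm.~2.1.1]{BLGGT}. Its reduction is the twist of $\rho|_{G_E}$ by $\psi/(\chi\circ N_{E/F})$. This character has the integral type $n-k/2-l$. So it is a Galois character, and locally above $p$ it is the reduction of a crystalline character with those weights. Untwisting gives the required lift.
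\end{proof}

\subsection{Cohomological vanishing}
Let $Y^\tor$ be a smooth projective toroidal compactification with simple normal crossings boundary $D$ (see \cite[\S2]{Di}, \cite[\S2]{SY}). Call $r$ \emph{ample} if $p(r_j-1)>r_{j+1}-1$ for all $j\in\Sigma$. The following argument is that of \cite[Thm.~4.8]{SY}. The new point is that $p$ need not be large compared with $\dim Y$.

\begin{lemma}\label{lem:kodaira}
If $r$ is ample, then $H^i(Y^\tor,\CA_{k,l}(-D))=0$ for $i>0$.
\end{lemma}
\begin{proof}
We have $\CA_{k,l}(-D)=\mathcal K_{Y^\tor}\otimes\CL$, where $\CL=\CA_{k-2,l+1}$. By \cite{DY}, a power of $\CL$ comes from an ample bundle on the minimal compactification. Subtracting a small effective $\Q$-divisor supported on $D$ gives an ample $\Q$-divisor $L$ with $\CO(\lceil L\rceil)=\CL$.

Since $\Omega^1(\log D)=\bigoplus\omega_j^2\delta_j^{-1}$ is a sum of line bundles, the maps $\Omega^1(\log D)^{\otimes i}\to\Omega^i(\log D)$ have sections. As $(Y^\tor,D)$ lifts to the Witt vectors, the construction of \cite{DI} therefore decomposes the Frobenius push-forward of $\Omega^\bullet(\log D)$ in all degrees.

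We claim that $H^i(\Omega^j(\log D)(-\lceil p^nL\rceil))=0$ for $i+j<\dim Y$ and all $n\ge0$. For large $n$ this is Serre vanishing. The divisor $D'=p\lceil p^nL\rceil-\lceil p^{n+1}L\rceil$ satisfies $0\le D'\le(p-1)D$, so $\Omega^\bullet(\log D)\to\Omega^\bullet(\log D)(D')$ is a quasi-isomorphism \cite[Lemma~3.3]{Ha}. The decomposition and the Hodge spectral sequence then carry the claim from $n+1$ to $n$. Take $n=j=0$ and apply Serre duality.
\end{proof}

Suppose that $r-h_J$ is ample for all $J\subset T$. Then cusp forms of these weights lift to characteristic zero, and the Koszul complex of the $H_j$ for $j\in T$ gives
\begin{equation}\label{euler}
H^i(Z_T,\CA_{k,l})=0\ \ (i>0,\ T\ne\emptyset),\qquad \dim H^0(Z_T,\CA_{k,l})_\gm=\mult V(T,r).
\end{equation}
Both assertions depend on $r$ only modulo the $b_j$ for $j\in T$. So there is no condition at a prime $\gq$ with $\Sigma_\gq\subset T$, as we may add a large multiple of $b_{\Sigma_\gq}$.

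\subsection{Blocks}\label{ss:blocks}
Let $a\notin T$. A non-zero section on $Z_T$ is either divisible by $H_a$, or has non-zero restriction to $Z_{T\cup\{a\}}$. By (G1) and finite-dimensionality, only finitely many divisions are possible.

Now fix $\gp$. By dividing and restricting, we can always pass to a stratum whose index set contains $\Sigma\smallsetminus\Sigma_\gp$, without changing the weight or the index set at $\gp$. We fix the resulting weight away from $\gp$. From now on $T$ denotes a proper subset of $\Sigma_\gp$, and $Z(T)=Z_{T\cup(\Sigma\smallsetminus\Sigma_\gp)}$. We write $\G(T,r)$ if $H^0(Z(T),\CA_{k,l})_\gm\ne0$. Thus
\begin{equation}\label{dich}
\G(T,r)\ \Longrightarrow\ \G(T,r-h_a)\ \text{ or }\ \G(T\cup\{a\},r)
\end{equation}
whenever $T\cup\{a\}\ne\Sigma_\gp$. We call these alternatives \emph{dividing} and \emph{restricting} at $a$.

The elements $a\notin T$ cut $\Sigma_\gp$ into \emph{blocks} $\{a-n_a+1,\dots,a\}$, each consisting of a string in $T$ followed by $a$. We name a block by its last element $a$, write $a^+$ for the next block, and call the block odd or even according to the parity of $n_a$. Put $s_a=\sum_{i=0}^{n_a-1}(-p)^ik_{a-i}$. By (G1), $\CA_{k,l}$ agrees on $Z(T)$ with $\bigotimes_a\omega_a^{s_a}$ up to torsion. The \emph{value} of the block is
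$$\mu_a=s_a-1\quad(n_a\text{ odd}),\qquad \mu_a=-s_a\quad(n_a\text{ even}).$$
If $r$ is normalized, the \emph{leading entry} $r_{a-n_a+1}$ equals $\lfloor\mu_a/p^{n_a-1}\rfloor$. Suppose there are at least two blocks, and put $n'=n_{a^+}$. Dividing at $a$ lowers $\mu_{a^+}$ by $p^{n'}$. It raises $\mu_a$ by $1$ if $a$ is odd, and lowers it by $1$ if $a$ is even. Restricting at $a$ merges $a$ and $a^+$ into a block of value
\begin{equation}\label{merge}
p^{n'}(\mu_a+1)-1-\mu_{a^+}\quad(a\text{ odd}),\qquad p^{n'}\mu_a+\mu_{a^+}\quad(a\text{ even}).
\end{equation}

\begin{lemma}\label{lem:neg}
The assertion $\G(T,r)$ is false in each of the following cases:
\begin{enumerate}
\item some even block has negative value;
\item all blocks are odd, of value $-1$;
\item for $e=0$ or $e=2$, we have $\mu_a\le p^{n_a}-1+e$ for all $a$, and $\mu_a\le-1-e$ for some $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
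(1) We generalize the argument of \cite{DK}. Let $a$ be the block, and let $J=\{a-1,a-3,\dots,a-n_a+1\}$. Take a point of $Z(T)$, and the fibre $(\PP^1)^J$ of $Z_J$ through it. The equations of $Z(T)$ indexed outside the block are sections of trivial bundles on this fibre, so they vanish on it. Only $|J|-1$ equations remain. So the point lies on a complete curve in $Z(T)$ on which $\deg\omega_i=0$ for all $i$ outside the block. Ampleness gives $\sum_{i<n_a}(-p)^i\deg\omega_a>0$, so $\deg\omega_a<0$. Hence $\CA_{k,l}$ has negative degree on the curve, and its sections vanish at the point.

(2) The bundle is torsion, so its sections on each component form a space of dimension at most one. By (G4), $Z(T)$ is the special fibre of a quaternionic Shimura variety of positive dimension. By strong approximation, $\SL_2(\A_{F,\mathbf f}^{(p)})$ preserves each component of the tower. It therefore acts trivially on the sections, whose eigenvalues are thus Eisenstein.

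(3) Take a counterexample with $T$ maximal, from which no sequence of divisions leads to another counterexample. By (1), the negative blocks are odd. If there is only one block, the bundle has negative degree on a curve or we are in case (2). So there are at least two.

Choose $a$ with $\mu_a$ minimal. If $\mu_a=-1$, we may assume by (2) that $\mu_{a^+}\ge0$. By \eqref{merge}, restricting at $a$ gives a merged block of value at most $\mu_a$, which contradicts maximality. So we can divide at $a$. If $e=0$, this makes $\mu_{a^+}$ negative, a contradiction. If $e=2$, then after dividing all values must be at least $-2$, with $\mu_a=-2$ and $\mu_{a^+}\le1$. Now restricting at $a$ gives a value at most $2(1-p^{n'})\cdot\frac12\le-4$, and dividing again gives $\mu_{a^+}\le1-p^{n'}\le-4$. Either is a contradiction.
\end{proof}

\subsection{Curves}
Suppose that $T=\Sigma_\gp\smallsetminus\{a\}$, so that $Z=Z(T)$ is a curve.

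\begin{proposition}\label{prop:curve}
If $\mu_a\ge0$, then $\G(T,r)$ implies $\N(T,r)$. Unless $f$ is odd and $\mu_a=0$, it implies moreover that a Serre weight of $\rho_\gp$ occurs in $V(T,r)$.
\end{proposition}
\begin{proof}
We first show that, for every $r$,
\begin{equation}\label{chi}
\dim H^0(Z,\CA_{k,l})_\gm-\dim H^1(Z,\CA_{k,l})_\gm=\mult V(T,r),
\end{equation}
where the factors of $V(T,r)$ away from $\gp$ are understood. For large $n$, this holds for $r+nh_a$, by \eqref{euler} applied to $r+nh_a+nb_T$. Adding $h_a$ changes both sides by the same amount, by \eqref{euler} for $Z_\Sigma$. This proves \eqref{chi}.

On each component of $Z$, the canonical degree is $2\deg\omega_a$, and $\deg\omega_a$ has sign $(-1)^{f-1}$. So $H^1(Z,\CA_{k,l})$ vanishes if $f$ is even or $\mu_a\ge2$. If $f$ is odd and $\mu_a=1$, it is Eisenstein, by Serre duality and the proof of Lemma~\ref{lem:neg}(2). In these cases \eqref{chi} and Lemmas~\ref{lem:algcris} and~\ref{lem:JH} give both assertions.

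It remains to treat odd $f$ with $\mu_a=0$. If $f=1$, then $\rho_\gp$ has a crystalline lift of weight $(1,l)$ by \cite[Thm.~1.3]{KLS}, and Proposition~\ref{prop:lift} applies. So let $f\ge3$. We represent the weight by $(e_a,l)$, and let $\CL$ be the corresponding bundle. We will produce two Serre weights of $\rho_\gp$.

First, $V_\gp$ gives a non-zero section of weight $(pe_{a+1},l)$ on the curve $Z(T+1)$. By \eqref{curveV} and the case already proved,
$$\sigma_1=\Sym_{a+1}^{p-2}\otimes{\det}^{\,l-e_{T+1}}$$
is a Serre weight of $\rho_\gp$.

Next let $\CH$ be the $\tau_{a-1}$-component of the de Rham cohomology of the universal abelian variety over $Z$. Its Hodge and conjugate lines coincide, and have degree $-p\deg\omega_a$. By \cite[Thm.~3.2]{Ka}, the $p$-curvature of $\CH$ is induced by the Frobenius pull-back of the Kodaira--Spencer map at $a$. So by (G1) it is non-zero and nilpotent, with kernel $\omega_{a-1}$. A line subbundle of degree greater than $\deg\omega_a$ would have vanishing second fundamental form. It would then be stable under the $p$-curvature, hence equal to $\omega_{a-1}$, which is absurd. So there is no such subbundle on any component. By Serre duality, the middle term of
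$$0\to\CL\to\CL\otimes\omega_{a-1}^{-1}\otimes\CH\to\CL\otimes\omega_a^{2p}\delta_{a-1}^{-1}\to0$$
has no $H^1$. Now $V(T,r)=0$ by \eqref{curveV}, so $H^1(Z,\CL)_\gm\ne0$ by \eqref{chi}. Hence the last term has a non-zero section in the $\gm$-part. By the case already proved, the irreducible representation
$$\sigma_2=\Sym_a^{2p-1}\otimes{\det}^{\,l-e_T-e_{a-1}}$$
is a Serre weight of $\rho_\gp$.

Let $r^*=e_T$, with twist $l-e_T$. Comparing entries and centres, we find that $\sigma_1=V(|r^*-h_a|)$ and $\sigma_2=V(|r^*-h_{a-1}|)$. Since $r^*_a=0$ and $r^*_{a-1}=1$, Proposition~\ref{prop:rigid}(2) applied at $a-1$ gives $\N(r^*)$. Finally, the normalization of $r$ is $(0,p-1,0,\dots,p-1,0)$, starting at $a+1$. For this representative, $r^*=|r-h_J|$ with $J=\{a+1,a+3,\dots,a-2\}$. So $\N(T,r)$ follows from \eqref{chainN}.
\end{proof}

\subsection{Local-global compatibility}
Define the \emph{height} of a block to be $\lfloor\mu_a/p^{n_a}\rfloor$. We consider normalized weights with the following property:
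\begin{itemize}
\item[$(*)$] $r\ge0$, and if there are at least two blocks, then each even block of positive height is preceded by an odd block whose value is at least that height.
\end{itemize}
When $T=\emptyset$ this says only that $r\ge0$. So Theorem~\ref{A}(1) is a special case of the following.

\begin{theorem}\label{thm:strata}
If $(T,r)$ satisfies $(*)$, then $\G(T,r)$ implies $\N(T,r)$.
\end{theorem}
\begin{proof}
We use induction on the number of blocks, and then on the number of possible divisions. The case of one block is Proposition~\ref{prop:curve}, so assume there are at least two.

\emph{Suppose that some block has positive height.} We will choose $a$ such that $a^+$ has positive height, and such that whichever alternative holds in \eqref{dich} satisfies $(*)$. The theorem then follows by induction from Lemma~\ref{lem:moves}.

If some even block has positive height, take it as $a^+$. Dividing at $a$ raises $\mu_a$ and lowers the height of $a^+$. Restricting gives an odd block, whose value is non-negative by $(*)$ and \eqref{merge}. Both preserve $(*)$.

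Otherwise, among the blocks $a$ for which $a^+$ has positive height, choose one of minimal height. Note that $a^+$ is odd. After dividing or restricting, all values are non-negative, by Lemma~\ref{lem:neg}(1) and \eqref{merge}. An even block of positive height can only arise by restricting at an odd block $a$, and by \eqref{merge} its height is at most that of $a$. If the latter is positive, then all blocks had positive height, so all were odd, and the block preceding $a$ has height at least that of $a$. So again $(*)$ is preserved.

\emph{Suppose now that $0\le r\le p-1$.} We first note that $\G(T,r')$ implies $\N(T,r')$ for any normalized $r'$ whose leading entries all lie in $[p-2,2p-3]$. Indeed, let $r''=r'+2b_T-h_J$ with $J\subset T$. For $j\in T$ we have $r''_j\ge p$ and $r''_{j+1}\le3p+2$. For $j\notin T$ we have $r''_j\ge p-2$ and $r''_{j+1}\le2p$. As $p\ge5$, the weight $r''$ is ample at $\gp$. So \eqref{euler} and Lemmas~\ref{lem:algcris} and~\ref{lem:JH} apply.

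Call a block \emph{low} if its leading entry is at most $p-3$. If no block is low, we are done. If $a^+$ is low, then dividing at $a$ would give $\mu_{a^+}\le-3$, which is excluded by Lemma~\ref{lem:neg}(3) with $e=2$. So $\G(T\cup\{a\},r)$ holds, and hence so does $\N(T\cup\{a\},r)$. There are now three cases.
\begin{itemize}
\item There is a second low block $b^+$. Then $\N(T\cup\{b\},r)$ holds for the same reason, and we apply Proposition~\ref{prop:rigid}(1).
\item The only low block is $b=a^+$, and $r_a\ne p-1$. Dividing at $b$ is excluded by Lemma~\ref{lem:neg}(3) with $e=0$. So $\N(T\cup\{b\},r)$ holds, and we apply Proposition~\ref{prop:rigid}(2).
\item The only low block is $a^+$, and $r_a=p-1$. Multiplication by $H_a$ gives $\G(T,r+h_a)$, and the leading entries of $r+h_a$ lie in $[p-2,2p-3]$. So $\N(T,r+h_a)$ holds, and we apply Proposition~\ref{prop:rigid}(3).\qedhere
\end{itemize}
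\end{proof}

\section{Existence of eigenforms}\label{sec:exist}

We now assume (TW) and prove Theorem~\ref{A}(2). By \cite{GK,GLS1,GLS2}, $\rho$ is algebraically modular of a regular weight $r$ if and only if, for each $\gp$, the factor of $V(r)$ at $\gp$ contains a Serre weight of $\rho_\gp$. In that case $\rho$ is geometrically modular of weight $r$ by \cite[Thm.~6.5.5]{DS2}.

\subsection{Partial Frobenius operators}
We identify forms which differ by partial Hasse invariants. We write $\kappa(g)$ for the minimal weight $k$ of a non-zero form $g$, and $\kappa(g)_\gp$ for its part in $\Sigma_\gp$. If $g$ gives rise to $\rho$, then $\kappa(g)\ge1$ by \cite[\S4]{DS2} (a refinement of \cite{DK}).

\begin{lemma}\label{lem:V}
Let $g$ be an eigenform giving rise to $\rho$, and let $g'=(1-\alpha V_\gp)g$ with $\alpha\ne0$. Then
$$\kappa(g')=\kappa(g)+\sum_{j\in\Sigma_\gp}\kappa(g)_jh_j.$$
\end{lemma}
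\begin{proof}
By (G3), the right side is $\kappa(V_\gp g)$. Viewed in that weight, $g$ is divisible by $H_j$ for all $j\in\Sigma_\gp$, so $g'$ is not. Suppose that $g'$ is divisible by $H_j$ for some $j\notin\Sigma_\gp$. Let $g_1\ne0$ be the restriction to $Z_j$ of the minimal form of $g$, divided as far as possible by the $H_i$ for $i\in\Sigma_\gp$. Then $g_1$ and $\alpha V_\gp g_1$ agree up to Hasse invariants at $\gp$, and neither is divisible by any of these. So the weight of $g_1$ satisfies $k_i=pk_{i-1}$ on $\Sigma_\gp$, and hence vanishes there. This contradicts Lemma~\ref{lem:neg}(2).
\end{proof}

\subsection{An optimal eigenform}
Suppose that $\rho$ is geometrically modular of a regular weight $(k,l)$. By \cite[\S10]{DS1}, for all sufficiently divisible $\gn$ prime to $p$, it arises from an eigenform $g$ of that weight and of level $U_1(\gn)$ which is killed by $T_v$ for all $v|\gn$. We define the operators $T_\gp$ in this weight by twisting to $l=0$. They commute, and their effect on $q$-expansions is left inverse to that of $V_\gp$, suitably normalized \cite[Prop.~6.8.1, Cor.~6.8.2]{Di}. So we may assume that $T_\gp g=\alpha_\gp g$ for all $\gp$. The form
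$$g_l=\prod_\gp(1-\alpha_\gp V_\gp)\,g$$
has $q$-expansion supported on indices prime to $\gn p$. By the formulas for the $T_v$ and the $q$-expansion Principle \cite[Props.~6.2.1, 6.5.1]{Di}, it is determined up to a scalar by $\rho$, $l$ and $\gn$.

By (G2), $\Theta_jg_l=g_{l-e_j}$ up to a non-zero scalar. So $g_l$ exists for every $l$. Enlarging $\gn$ can only lower $\kappa(g_l)$, so we may assume it leaves $\kappa(g_l)$ unchanged for all $l$.

By Lemma~\ref{lem:V}, $\kappa(g)_\gp$ has at most two possible values for given $l$. If $\alpha_\gp=0$, it is $\kappa(g_l)_\gp$. If $\alpha_\gp\ne0$, it is a smaller weight determined by $\kappa(g_l)_\gp$. Similarly, for $j\in\Sigma_\gp$ we have $\Theta_jV_\gp=0$, while $\Theta_j$ commutes with the other $V_\gq$ up to scalars. So the lemma gives
\begin{equation}\label{thetakappa}
\kappa(\Theta_j^ng)_\gp=\kappa(g_{l-ne_j})_\gp\qquad(n\ge1).
\end{equation}

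Let $\CR_\gp(l)$ be the set of regular $r\in\Z^{\Sigma_\gp}$ such that $V(r)$, with twist $l$, contains a Serre weight of $\rho_\gp$. It is non-empty, by \eqref{euler} applied to a multiple of $g_l$ by a large power of $\prod H_j$. Every element of $\prod_\gp\CR_\gp(l)$ is the weight of a form $g$ as above. For each $\gp$ choose $r_\gp\in\CR_\gp(l)$, if possible with $\kappa(g_l)_\gp\not\le_\Ha r_\gp+1$, and let $g_l^*$ be a resulting form. Since there are only two possible values at each prime,
\begin{equation}\label{optimal}
\kappa(g_l^*)_\gp\le_\Ha\kappa(g_l)_\gp,\qquad \kappa(g_l^*)_\gp\le_\Ha r+1\quad\text{for all }r\in\CR_\gp(l).
\end{equation}

\subsection{Lowering the weight}
Theorem~\ref{A}(2) follows by applying the next result at every $\gp$.

\begin{theorem}\label{thm:exist}
Let $r\in\Z^{\Sigma_\gp}$ be non-zero with $r\ge0$, and suppose that $\N(r)$ holds with twist $l$. Then $\kappa(g_l^*)_\gp\le_\Ha r+1$.
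\end{theorem}
\begin{proof}
We use induction on $\sum r_j$.

\emph{Suppose first that $r\le p$.} If $r$ is regular, then $r\in\CR_\gp(l)$ and we are done. So we may assume $f\ge2$. We will use Lemma~\ref{lem:moves}(1) and Proposition~\ref{prop:cone} to see that certain weights lie in the sets $\CR_\gp$. Each of them has entries in $[1,2p+1]$, with an entry $2p+1$ only after an entry at least $2$, so the proposition applies.

The first is $r+h_{\Sigma_\gp}$. So we can view $g=g_l^*$ in weight $r+h_A$, for a set $A\subset\Sigma_\gp$ such that $g$ is not divisible by $H_j$ for any $j\in A$. We must show that $A=\emptyset$. If $r_{j+1}\ge2$, then $r+h_{\Sigma_\gp}-h_j\in\CR_\gp(l)$. Therefore
\begin{equation}\label{Asmall}
j\in A\ \Longrightarrow\ r_{j+1}\le1.
\end{equation}

We use the following observation. Let $j\in A$ and $i\in\Sigma_\gp$, and suppose that $r+b_i+h_J\in\CR_\gp(l-e_i)$ for some $J\not\ni j$. Then $g^*_{l-e_i}$ exists in that weight. By \eqref{thetakappa}, the forms $\Theta_i^2g$ and $\Theta_ig^*_{l-e_i}$ have the same minimal weight at $\gp$. Hence $\Theta_i^2g$, viewed in weight $r+h_A+2b_i$, is divisible by $H_j$.

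If $A=\Sigma_\gp$, then $r\le1$, and we choose $j$ with $r_j=1$. The observation applies with $i=j$ and $J=\Sigma_\gp\smallsetminus\{j\}$. But the $j$-th component of the weight $k$ of $g$ is $p+1$, so (G2) shows that $\Theta_j^2g$ is not divisible by $H_j$. This is a contradiction.

If $\emptyset\ne A\ne\Sigma_\gp$, choose $j\in A$ with $i=j+1\notin A$. The observation applies with $J=\Sigma_\gp\smallsetminus\{i,j\}$. So $\Theta_i^2$ kills the non-zero section $g|_{Z_j}$. Let $H_i^o$ be the exact power of $H_i$ dividing this section. By (G2), $(k_i+o)(k_i+o+1)\equiv0\bmod p$, where $k_i=r_i+1+p$ is congruent to $1$ or $2$. Hence $o\ge p-3\ge2$, and so
$$\G(\{j\},\,r+h_A-2h_i)$$
holds for some weight away from $\gp$. By \eqref{Asmall}, all entries of $r+h_A$ are at most $p+1$, and the block $\{j,i\}$ has value at most $p^2-1$. After subtracting $2h_i$, the block following $i$ has value at most $-3$. This contradicts Lemma~\ref{lem:neg}(3). So $A=\emptyset$.

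\emph{Suppose now that $r_{j+1}>p$ for some $j$.} Take $r'$ as in Lemma~\ref{lem:descent}; the theorem holds for $r'$ by induction. If $r'=r-h_j$, there is nothing to prove. If $r'=r-b_j$, apply $\Theta_j$ to $g^*_{l+e_j}$, and use \eqref{thetakappa} and \eqref{optimal}.

In the remaining case, put $i=j+1$ and $n=p-r'_i$, so that $1\le n\le p-1$ and $r=r'+n(b_i-h_i)$. View $g=g^*_{l+ne_i}$ in weight $r'$. As before, it suffices to show that $\Theta_i^ng$ is divisible by $H_i^n$. We argue as for Tate's $\theta$-cycles. Suppose that the exact power is $H_i^o$ with $o<n$. For $n\le m\le p-1$, the $i$-th component of the weight of $\Theta_i^mg/H_i^o$ is congruent to $1-n+m+o$, which lies in $[1,p-1]$. By (G2), the exact power of $H_i$ dividing $\Theta_i^pg$ is therefore still $H_i^o$. But $\Theta_i^pg$ is divisible by $H_i^p$, a contradiction.
\end{proof}

\section{The conjectures of Diamond and Sasaki}\label{sec:conj}

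\subsection{Proof of Theorem~\ref{B}}
Part (1) and the first assertion of (2) follow from Theorem~\ref{A} and Proposition~\ref{prop:lift}.

Suppose that $\rho$ is geometrically modular of weight $(k,l)$, and that $k$ is regular and in the minimal cone on $\Sigma_\gp$. Then the factor of $V(r)$ at $\gp$ contains a Serre weight of $\rho_\gp$. For $f_\gp\ge2$ this follows from Theorem~\ref{A}(1) and Proposition~\ref{prop:cone}. For $f_\gp=1$ it is Proposition~\ref{prop:curve}. Applying this at all $\gp$, together with the results recalled at the start of \S\ref{sec:exist}, gives (3). Applying it at one $\gp$, and choosing Serre weights of $\rho$ at the other primes, we obtain a crystalline lift of $\rho_\gp$ of weight $(k,l)$ from Lemma~\ref{lem:algcris}. With (1), this completes (2).

For (4), take $k_{\min}=\kappa(g_l^*)$. Let $g$ be any eigenform for $\rho$ with twist $l$. Then $\kappa(g)\ge1$, and by Theorem~\ref{A}(1) every $\rho_\gp$ has a Wach lattice of weight $(\kappa(g),l)$. If $\kappa(g)$ were identically $1$ on $\Sigma_\gp$, then $\rho_\gp$ would be scalar on inertia, by Proposition~\ref{prop:lift}. So Theorem~\ref{thm:exist} gives $k_{\min}\le_\Ha\kappa(g)$. Conversely, multiplying $g_l^*$ by partial Hasse invariants gives every $k\ge_\Ha k_{\min}$.\qed

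\subsection{Proof of Theorem~\ref{C}}
The dimension count below is used in \cite[\S1.1]{KLS} for a weight outside the minimal cone. The point here is that it also applies inside the cone. Let $K/\Q_p$ be unramified of degree $3$. The weight
$$k=(1,p,2p+2)=(2,2,2)+h_0+2h_1$$
lies in the minimal cone, since $p^2\ge2p+2$.

Consider the locus in the Emerton--Gee stack of representations of $G_K$ with a crystalline lift of a given weight. Its dimension is the number of embeddings at which the weight is regular \cite[Thm.~4.8.14]{EG}. So some $\bar r:G_K\to\GL_2(\Fpbar)$ has a crystalline lift of weight $((2,2,2),0)$, but none of weight $(k,0)$. By \cite[Appendix~A]{GK}, there are a totally real field $F$ with $F_\gp\cong K$ for all $\gp|p$, and a representation $\rho$ satisfying (TW), such that each $\rho_\gp$ is an unramified twist of $\bar r$. Then $\rho$ is geometrically modular of parallel weight $2$ with $l=0$. Multiplying by partial Hasse invariants, it is also geometrically modular of weight $(k,0)$ on every $\Sigma_\gp$. But no $\rho_\gp$ has a crystalline lift of that weight.\qed

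\end{document}
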